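\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Causal geodesics and convex neighborhoods\\ for rough solutions of the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a spacetime with Lipschitz metric and bounded Ricci tensor every causal vector is tangent to one and only one geodesic, and that this geodesic is a H\"older continuous function of the vector and of the metric. Thus the Einstein equations lower by one full derivative the classical $C^{1,1}$ threshold for the determinism of free fall. No symmetry, gauge condition or bound on the Weyl tensor is assumed.

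If $\p g\in L^2_tC^\alpha$ and $\Ric\in L^1_tC^\alpha$, we also recover Whitehead's convex neighborhoods for causal geodesics, together with Gauss' Lemma and the local maximization of proper time. This class contains the $H^s$ vacuum solutions, $s>2$, of the low regularity Cauchy problem. Counterexamples show that uniqueness fails if the Lipschitz condition is relaxed to $W^{1,p}$, if the Ricci tensor is only in $L^p$, or if the vector is spacelike.
\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $M$ be a smooth manifold of dimension $n\ge2$, and let $g$ be a continuous time oriented metric of signature $(-,+,\dots,+)$ with locally square integrable first derivatives. Its Ricci tensor is the distribution
\begin{equation}\label{ric}
\Ric_{\mu\nu}=\p_\lambda\Gamma^\lambda_{\mu\nu}-\p_\mu\Gamma^\lambda_{\lambda\nu}
+\Gamma^\lambda_{\lambda\sigma}\Gamma^\sigma_{\mu\nu}-\Gamma^\lambda_{\mu\sigma}\Gamma^\sigma_{\lambda\nu},
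\end{equation}
so the Einstein equations make sense for $g$. The equation of free fall,
\begin{equation}\label{geo}
\ddot\gamma+\Gamma(\dot\gamma,\dot\gamma)=0,
\end{equation}
seems to need much more, since the Picard--Lindel\"of theorem asks for $g\in C^{1,1}$.

At that regularity the local theory is complete. Minguzzi \cite{M}, and Kunzinger, Steinbauer, Stojkovi\'c and Vickers \cite{KSS,KSSV}, showed that the exponential map is locally bi-Lipschitz, that Whitehead's convex neighborhoods \cite{Wh} exist, and that causal geodesics locally maximize proper time. The examples of Hartman and Wintner \cite{HW} show that such results fail in $C^{1,\alpha}$ for every $\alpha<1$. For this reason $C^{1,1}$ is proposed in \cite{M} as the optimal setting for causality theory.

However, as Chru\'sciel and Grant stressed \cite{CG}, the spacetimes for which a rough causality theory is needed lie below this threshold. They are not arbitrary rough metrics, for they solve the Einstein equations. We shall show that this is enough to restore the theory of causal geodesics.

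\subsection{Examples: impulsive waves and rough Cauchy developments}

We consider two classes of metrics. The symbol $\p g$ stands for all the first derivatives, including the time derivative.

\begin{definition}
The metric $g$ is of \emph{class I} if it is locally Lipschitz and $\Ric\in L^\infty_{loc}$. It is of \emph{class II} if, for some $\alpha\in(0,1)$, $M$ is covered by charts $z=(t,X)$, with spacelike level sets of $t$, in which locally
\[
\p g\in L^2_tC^\alpha_X,\qquad \Ric\in L^1_tC^\alpha_X .
\]
\end{definition}

Class I consists of the Lipschitz solutions of the Einstein equations with bounded energy-momentum tensor. It includes Lipschitz shock wave solutions and impulsive gravitational waves, such as Penrose's
\[
-2\,\dd u\,\dd v+(1+u_+)^2\dd x^2+(1-u_+)^2\dd y^2,\qquad u_+=\max(u,0)<1 .
\]
This metric is Ricci flat and its Weyl tensor is a Dirac measure, so no change of coordinates makes it $C^{1,1}$. The situation is therefore unlike the Riemannian one, where the Ricci tensor controls the regularity of the metric \cite{DK}.

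Class II contains the $C^{1,\alpha}$ metrics with H\"older Ricci tensor. It also contains the four-dimensional vacuum solutions in wave coordinates with data in $H^s\times H^{s-1}$, $s>2$, studied by Klainerman and Rodnianski \cite{KR2} and by Smith and Tataru \cite{ST}. Indeed, the Strichartz estimates of \cite{ST} give $\p g\in L^2_tC^\alpha_X$ for some $\alpha>0$ (compare \cite[Sect.~1.2]{Wa}). For $s<5/2$ these metrics need not be Lipschitz.

\subsection{The geodesic flow of a Lipschitz metric}

For a Lipschitz metric $\Gamma$ is defined only almost everywhere, so we must first give a meaning to Eq.~\eqref{geo}. Let $g_\eps=\varrho_\eps*g$ be a standard mollification in a chart, and let $\Gamma_\eps$ be its connection. Causal vectors are always non-zero.

\begin{proposition}\label{trace}
Let $g$ be of class I and let $\gamma$ be any $C^{1,1}$ causal curve. Then $\Gamma_\eps(\dot\gamma,\dot\gamma)$ has a weak-$*$ limit $\Gamma[\gamma]$ in $L^\infty_{loc}$. The acceleration $\ddot\gamma+\Gamma[\gamma]$ is a vector field along $\gamma$, independent of the chart and of the mollifier.
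\end{proposition}

\begin{definition}
A $C^1$ causal curve $\gamma$ is a \emph{geodesic} if, in charts, $\ddot\gamma+\Gamma_\eps(\dot\gamma,\dot\gamma)\to0$ in the sense of distributions.
\end{definition}

For $C^1$ metrics this is the classical equation. In class II, where we use the charts of Definition 1, it says that $\dot\gamma$ is absolutely continuous and that Eq.~\eqref{geo} holds almost everywhere. In class I it says that $\gamma$ is $C^{1,1}$ with zero acceleration. Our main result is the following.

\begin{theorem}\label{main}
Let $g$ be a locally Lipschitz Lorentzian metric with locally bounded Ricci tensor.
\begin{itemize}
\item[(a)] Every causal vector is the initial vector of exactly one maximally extended geodesic.
\item[(b)] Let $\gamma\colon[0,1]\to M$ be a causal geodesic, $O$ a relatively compact neighborhood of its image, and $K>0$. There are $C,\kappa>0$ with the following property. Let $\tilde g$ be a Lipschitz metric with $|\p\tilde g|+|\Ric(\tilde g)|\le K$ on $O$, let $\tilde v$ be $\tilde g$-causal, and let
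\[
\fd=\|g-\tilde g\|_{C^0(O)}+\operatorname{dist}(\dot\gamma(0),\tilde v)
\]
be sufficiently small. Then the $\tilde g$-geodesic with initial vector $\tilde v$ exists on $[0,1]$, and its $C^1$ distance from $\gamma$ is at most $C\fd^\kappa$.
\item[(c)] Every locally maximizing absolutely continuous causal curve is a geodesic up to parametrization.
\end{itemize}
\end{theorem}

Norms and distances in (b) refer to an auxiliary smooth Riemannian metric.

Let us compare this with earlier work. For general Lipschitz metrics Steinbauer \cite{S} proved that Eq.~\eqref{geo} has solutions in the sense of Filippov, and Lange, Lytchak and S\"amann \cite{LLS} proved that maximizers are such solutions. Filippov's notion is too weak for uniqueness. For the flat metric $-\dd t^2+a(x)^2\dd x^2$, where $a>0$ and $a'$ takes each of the values $\pm1$ on a set of positive measure in every interval, it allows any acceleration with $|\ddot x|\le\dot x^2/a$.

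Uniqueness has been proved for explicit families of impulsive waves, by using their piecewise smoothness \cite{PSSS}. Reintjes and Temple \cite{RT} obtained it for rough connections whose full curvature tensor is in $W^{1,p}$, $p>n$, in which case the metric is $C^{1,1}$ in suitable coordinates; see also \cite{KRSV}. LeFloch and Smulevici \cite{LS} found traces of the Christoffel symbols on timelike curves in $T^2$ symmetry. Lipschitz metrics with Ricci curvature bounded from below are the subject of the singularity and comparison theorems of \cite{CGHKS,BS}.

\subsection{Convex neighborhoods and Gauss' Lemma}

For an open set $\cC$ and $o\in\cC$, let $\Omega_o$ consist of $0$ and of the future causal vectors at $o$ whose geodesic stays in $\cC$ on $[0,1]$.

\begin{theorem}\label{convex}
Let $g$ be of class II. Every causal vector is the initial vector of exactly one maximally extended geodesic. Moreover, every point has arbitrarily small globally hyperbolic open neighborhoods $\cC$ such that, for every $o\in\cC$:
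\begin{itemize}
\item[(a)] The map $\exp_o\colon\Omega_o\to J^+_\cC(o)$ is a homeomorphism. It restricts to a locally bi-Lipschitz map of the timelike vectors onto $I^+_\cC(o)$.
\item[(b)] The causal geodesic from $o$ to $q\in J_\cC^+(o)$ is strictly longer than any other absolutely continuous causal curve in $\cC$ with the same endpoints, curves being identified up to parametrization.
\item[(c)] The function $D_o^2(q)=g(\exp_o^{-1}q,\exp_o^{-1}q)$ is $C^1$ on $I_\cC^+(o)$, and $\dd D_o^2=2g(P,\cdot)$, where $P$ is the final velocity of that geodesic parametrized on $[0,1]$.
\end{itemize}
\end{theorem}

\begin{corollary}
The conclusions of Theorem \ref{convex} hold for the $H^s$ vacuum solutions, $s>2$, provided by \cite{ST}.
\end{corollary}

Null hypersurfaces of such metrics, or of their frequency truncations, are studied in depth in \cite{KR2,ST,Wa}, and the null injectivity radius is estimated in \cite{KR3}. Those works use Sobolev or curvature flux bounds. The injectivity radius estimates of Chen and LeFloch \cite{CL} use a bound on the full curvature tensor. Theorem \ref{convex} needs neither, and treats timelike and null geodesics together in all dimensions.

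\subsection{Optimality of the assumptions}

\begin{theorem}\label{sharp}
The following examples exist in dimension four.
\begin{itemize}
\item[(a)] A metric in $\bigcap_{p<\infty}W^{1,p}_{loc}$ with H\"older Ricci tensor, and a $C^{1,\alpha}$ metric with $\Ric\in\bigcap_{p<\infty}L^p_{loc}$, each having distinct timelike geodesics, and also distinct null geodesics, with a common initial vector. These curves are $C^2$ and, after the initial point, run in the open set where the metric is smooth.
\item[(b)] A $C^1$ metric with H\"older Ricci tensor, and a $C^{1,\alpha}$ metric with continuous Ricci tensor, each having a timelike geodesic no segment of which is maximizing.
\item[(c)] A Ricci flat $C^{1,\alpha}$ metric having distinct spacelike geodesics with a common initial vector.
\end{itemize}
Here $\alpha\in(0,1)$ is arbitrary.
\end{theorem}

By (a), neither $L^\infty$ bound in Theorem \ref{main} can be replaced by an $L^p$ bound. By (b), neither H\"older condition in Theorem \ref{convex} can be replaced by continuity. By (c), the restriction to causal geodesics is necessary in both theorems. We make no claim about the endpoint $s=2$, nor about Lipschitz bounds for $\exp_o$ up to the null boundary of $\Omega_o$.

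\subsection{Some applications}

\emph{High-frequency limits.} Suppose that smooth vacuum metrics $g_k$ converge locally uniformly, with locally bounded first derivatives, to a Lorentzian metric $g$. This is Burnett's setting \cite{B}, in which $g$ need not be vacuum. By Eq.~\eqref{ric} it is of class I. Theorem \ref{main}(b) shows that causal geodesics of $g_k$ with convergent initial vectors converge in $C^1$ to those of $g$, although the connections converge only weakly.

\emph{Changes of coordinates.} The natural coordinate changes for Lipschitz metrics are $C^{1,1}$, and the invariance of Filippov geodesics under them is left open in \cite[Sect.~3.1]{LLS}. The causal geodesics of class I are invariant. Indeed, if $\phi$ is a $C^{1,1}$ diffeomorphism, then locally $\phi_\eps^*g_\eps\to\phi^*g$ uniformly, with bounded first derivatives and Ricci tensors. It suffices to apply Theorem \ref{main}(b) on both sides.

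\emph{Singularity theorems.} In class I each causal vector has a definite affine lifetime. Thus causal geodesic incompleteness involves no choice among the solutions of the geodesic equation.

\subsection{Strategy and technical preliminaries}\label{prel}

The proof of Theorem \ref{main} compares two rates. A causal geodesic of $g$ solves the geodesic equation of $g_\eps$ with an integrated error $\eps^{1/15}$ (Sect.~\ref{one}). Over a time $t$, the null geodesic flow of $g_\eps$ amplifies errors only by a factor of about $\eps^{-Ct}$, although the curvature of $g_\eps$ can be of order $1/\eps$ (Sect.~\ref{two}). For small $t$ the first rate wins.

This scheme is modeled on Yudovich's theorem \cite{Y}, and the logarithmic estimate behind it on that of Beale, Kato and Majda \cite{BKM}. The control of null hypersurfaces by a combination of transport and elliptic equations goes back to \cite{CK}. The special form of $\Ric(v,v)$ for null $v$ was exploited in \cite{KR1}. We reduce timelike questions to null ones by adding a spatial dimension, a device used systematically in \cite{M2}.

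For a constant Lorentzian matrix $G$ put
\[
(\cR_Gh)_{\mu\nu}=G^{\lambda\sigma}(\p_\lambda\p_\mu h_{\sigma\nu}+\p_\lambda\p_\nu h_{\sigma\mu}
-\p_\lambda\p_\sigma h_{\mu\nu}-\p_\mu\p_\nu h_{\lambda\sigma}).
\]
Let $\mathsf q$ denote any quadratic form in $\p g$ with coefficients smooth in $g$. For a smooth metric,
\begin{equation}\label{princ}
2\Ric(z)=(\cR_{g(z)}g)(z)+\mathsf q .
\end{equation}
For a rough one, Eq.~\eqref{ric} gives $\cR_Gg=2\Ric+\mathsf q+\p((G^{-1}-g^{-1})\p g)$, with contractions understood. Hence
\begin{equation}\label{moll}
\cR_Gg_\eps(z)=(2\Ric+\mathsf q)_\eps(z)+\int\p\varrho_\eps(y)\,\big(G^{-1}-g^{-1}(z-y)\big)\,\p g(z-y)\,\dd y .
\end{equation}
The next lemma is a commutator estimate of Friedrichs type; compare \cite{CGHKS} for class I.

\begin{lemma}\label{fried}
Locally, and uniformly for small $\eps$, we have in classes I and II respectively
\[
\|\Ric(g_\eps)\|_\infty\le C(\|\Ric\|_\infty+\|\p g\|_\infty^2),\qquad
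\|\Ric(g_\eps)\|_{L^1C^\alpha}\le C(\|\Ric\|_{L^1C^\alpha}+\|\p g\|^2_{L^2C^\alpha}).
\]
\end{lemma}

\begin{proof}
Use Eqs.~\eqref{princ} and \eqref{moll} with $G=g_\eps(z)$. Let $\|\cdot\|$ be the $L^\infty$ norm in class I and the $L^2C^\alpha$ norm in class II. In the latter case $g\in L^\infty C^\alpha$, because $\p g\in L^1C^\alpha$. By translation invariance $\|g-g(\cdot-y)\|\le|y|\,\|\p g\|$. As $C^\alpha$ is an algebra, $\|g_\eps^{-1}-g^{-1}(\cdot-y)\|\le C\eps\|\p g\|$ on the support of $\varrho_\eps$. The claim follows from $\|\p\varrho_\eps\|_{L^1}\le C/\eps$ and H\"older's inequality in $t$.
\end{proof}

Fix a mollifier and a small $\delta>0$, depending only on it, on $n$ and on $\alpha$. Let $\eta$ be the Minkowski matrix. Near any point we make a linear change of coordinates which preserves the level sets of $t$, followed by a dilation and a constant rescaling of the metric. By Lemma \ref{fried} we can arrange in this way that $g$ and all the $g_\eps$, $0<\eps\le1$, satisfy on the box $|t|,|X|\le10$
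\begin{align}
|g-\eta|+|\p g|+|\Ric|&\le\delta&&\text{(class I)},\label{NI}\\
\|g-\eta\|_{L^\infty C^\alpha}+\|\p g\|_{L^2C^\alpha}+\|\Ric\|_{L^1C^\alpha}&\le\delta&&\text{(class II)}.\label{NII}
\end{align}
We then say that $g$ is \emph{normalized}. Our curves start in $|t|,|X|\le1$ and are followed for a time at most $1$, so they remain well inside the box. We take them future directed, as the other case follows by reversing $t$.

Finally, the \emph{lift} of $g$ is the metric $\hat g=g+\dd y^2$ on $M\times\R$. It has the same Christoffel symbols and Ricci tensor as $g$, and we mollify it by $\hat g_\eps=g_\eps+\dd y^2$.

\section{Proofs I: The connection along causal curves}\label{one}

\subsection{Existence of the trace (Proposition \ref{trace})}

Assume \eqref{NI}. Let $\gamma$ be causal, with $K^{-1}\le|\dot\gamma|\le K$ and $|\ddot\gamma|\le K$. Constants may depend on $K$. Put $\theta=1/15$. We claim that, for $\eps/2\le\eps'\le\eps$ and every parameter interval $I$,
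\begin{equation}\label{dyad}
\Big|\int_I(\Gamma_\eps-\Gamma_{\eps'})(\dot\gamma,\dot\gamma)\,\dd s\Big|\le C\eps^\theta .
\end{equation}
The integrand is bounded, so we may take $\eps$ small. Let $T=\eps^{-1/3}$. It is enough to show that the average over an interval of length $\eps T$ is $O(T^{-1/5})$.

Take this interval to be $[0,\eps T]$, translate so that $\gamma(0)=0$, and put
\[
v=\dot\gamma(0),\quad G=g(0),\quad h(z)=\eps^{-1}(g_\eps-g_{\eps'})(\eps z),\quad
\bar h(z)=\frac1T\int_0^Th(z+sv)\,\dd s .
\]
For $|z|\le CT$ the tensor $h$ and its derivatives are uniformly bounded, and Eq.~\eqref{moll} gives $|\cR_Gh|+|\p\cR_Gh|\le C\eps T\le C/T$. The same bounds hold for $\bar h$. In addition, $\p_v\bar h$ and its derivatives are $O(1/T)$.

We have $\gamma(\eps s)/\eps=sv+O(\eps T^2)$ and $\eps T^2=1/T$. Hence the average in question is
\[
G^{\mu\lambda}\big(\p_v\bar h_{\lambda v}-\tfrac12\p_\lambda\bar h_{vv}\big)(0)+O(1/T).
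\]
So we have to prove that $w=\bar h_{vv}$ satisfies $|\p w(0)|\le CT^{-1/5}$.

We can assume that $v$ is null, by passing to $G+\dd y^2$ and adding a multiple of $\p_y$ to $v$. Complete $v$ to a null frame $v,\bar v,e_i$, uniformly bounded together with its dual, so that
\[
G^{-1}=v\otimes\bar v+\bar v\otimes v+\sum_ie_i\otimes e_i .
\]
Let $\Delta=\sum\p_i^2$. The $vv$ and $v\bar v$ components of $\cR_G\bar h$ give
\begin{equation}\label{screen}
|\Delta\,\p w|\le C/T,\qquad
\p_{\bar v}^2w=\sum_i\p_i(\p_i\bar h_{v\bar v}-\p_{\bar v}\bar h_{iv})+O(1/T).
\end{equation}
Let $\tilde w$ be the convolution of $w$, in the directions $e_i$ only, with a radial bump function of radius $R=T^{2/5}$. The first estimate in \eqref{screen} and the mean value formula give $|\p w-\p\tilde w|\le CR^2/T$. Clearly $|\p_i\tilde w|\le C/R$ and $|\p_v\tilde w|\le C/T$. The second formula in \eqref{screen} gives $|\p_{\bar v}^2\tilde w|\le C/R$. Since $\tilde w$ is bounded, Taylor's formula on a segment of length $R^{1/2}$ yields $|\p_{\bar v}\tilde w(0)|\le CR^{-1/2}$. As $R^2/T=R^{-1/2}=T^{-1/5}$, the claim is proved.

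Summing \eqref{dyad} over dyadic scales, we obtain the weak-$*$ limit $\Gamma[\gamma]$ and the estimate
\begin{equation}\label{rate}
\Big|\int_I\big(\Gamma_\eps(\dot\gamma,\dot\gamma)-\Gamma[\gamma]\big)\,\dd s\Big|\le C\eps^\theta .
\end{equation}
Let $\tilde g,\tilde\gamma$ be a second pair with the same bounds, $\tilde\gamma$ being $\tilde g$-causal, and let $\fd=\|g-\tilde g\|_\infty+\|\gamma-\tilde\gamma\|_{C^1}$. The two mollified integrands differ by $O(\fd/\eps)$. Choosing $\eps=\fd^{1/2}$ we get
\begin{equation}\label{cont}
\Big|\int_I\big(\Gamma[\gamma]-\tilde\Gamma[\tilde\gamma]\big)\,\dd s\Big|\le C\fd^{\theta/2}.
\end{equation}

It remains to prove invariance. In any chart, and with any mollifier, form the smooth metrics $g_\eps-C\eps\,\dd t^2$. For large $C$ the curve $\gamma$ is causal for them. They converge uniformly to $g$ with bounded first derivatives, and their Ricci tensors are bounded by Eq.~\eqref{moll}. These properties hold in every chart. By \eqref{cont} the accelerations of $\gamma$ for these metrics converge to $\ddot\gamma+\Gamma[\gamma]$, whichever chart and mollifier are used to compute the latter. \qed

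\subsection{Limits of geodesics}

\begin{lemma}\label{limit}
Let $g$ be normalized, of either class.
\begin{itemize}
\item[(i)] Along a causal geodesic $g(\dot\gamma,\dot\gamma)$ is constant, and $|\dot\gamma|$ changes by a bounded factor.
\item[(ii)] Let $g_k=g$, or $g_k=g_{\eps_k}$ with $\eps_k\to0$. Let $\gamma_k$ be causal geodesics of $g_k$ whose initial vectors have a non-zero limit. Then a subsequence converges in $C^1$ to a causal geodesic of $g$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivative of $g_\eps(\dot\gamma,\dot\gamma)$ is $2g_\eps(\ddot\gamma+\Gamma_\eps(\dot\gamma,\dot\gamma),\dot\gamma)$, which tends weakly to zero. Moreover $|\dd\dot\gamma/\dd t|\le Cb(t)|\dot\gamma|$, where $b=\delta$ in class I and $b=\|\p g(t)\|_{C^\alpha}$ in class II. This proves (i). It also shows that the velocities in (ii) are bounded and equicontinuous. We pass to the limit in the equation by \eqref{cont} in class I, and by the convergence $\p g_k\to\p g$ in $L^2_tC^0_X$ in class II.
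\end{proof}

In particular, geodesics exist for all causal initial vectors. By (i), the causal geodesics of $g$ are the projections of the null geodesics $(\gamma(s),ms+y_0)$ of $\hat g$, where $m^2=-g(\dot\gamma,\dot\gamma)$.

\section{Proofs II: Null hypersurfaces of smooth metrics}\label{two}

In this section $X\in\R^n$, $n\ge2$, since the results will be applied to lifts. Until Proposition \ref{flow} the metric $g$ is smooth and satisfies \eqref{NI} or \eqref{NII}. Constants $C$ are independent of $g$ and $\delta$, while $C_g$ may depend on $g$.

\subsection{The structure equation}

For $\zeta\in\R^n\setminus\{0\}$ let $\cH(z,\zeta)>0$ be such that $\xi=-\cH\,\dd t+\zeta\cdot\dd X$ is null. This is a smooth function of $g(z)$ and $\zeta$, equal to $|\zeta|$ when $g=\eta$. Write $\xi^\sharp=\xi^0v$, with $v^0=1$. Differentiating the null condition gives
\begin{equation}\label{dH}
v=(1,\cH_\zeta),\qquad \p_\lambda\cH=-\tfrac12\xi^0(\p_\lambda g)(v,v).
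\end{equation}
With a prime denoting $\dd/\dd t$, the null geodesics solve
\begin{equation}\label{ham}
X'=\cH_\zeta,\qquad \zeta'=-\cH_X .
\end{equation}
By homogeneity this system induces a flow $\Psi_{t,s}$, from time $s$ to time $t$, on the pairs $Y=(X,\varpi)$, where $\varpi=\zeta/|\zeta|\in S^{n-1}$.

Consider a null geodesic. After a translation and a rotation we have $X=(x,u)\in\R^{n-1}\times\R$, $X(0)=0$ and $\varpi(0)=(0,-1)$. Put $\zeta=e^{-N}(p,-1)$, $H(z,p)=\cH(z,p,-1)$ and $F=H_x+pH_u$. Then \eqref{ham} reads
\begin{equation}\label{char}
x'=H_p,\qquad u'=p\cdot H_p-H,\qquad p'=-F,\qquad N'=-H_u .
\end{equation}
The solutions with $u=p=N=0$ at $t=0$ are the characteristics of
\begin{equation}\label{HJ}
\p_tf+H(t,x,f,\nabla f)=0,\qquad f(0,\cdot)=0 .
\end{equation}
They generate the null hypersurface $u=f(t,x)$, on which $p=\nabla f$. The given geodesic is the \emph{central} characteristic, issued from $x=0$. We solve \eqref{HJ} on
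\[
\cD_T=\{0\le t\le T,\ d\ge0\},\qquad d=1-t-|x|,\qquad T\le1/2 .
\]
Functions are restricted to the graph and regarded as functions of $(t,x)$. The operators $\p_i$ and $\nabla$ act on these restrictions. Put
\[
V=H_p,\qquad D=\p_t+V\cdot\nabla,\qquad U=(p,N),\qquad W=\nabla U=(Q,Z).
\]
By \eqref{char}, $|U|+|V|\le C\delta$. Hence along a characteristic
\begin{equation}\label{dist}
d(s)\ge d(t)+(t-s)/2\quad(s\le t),\qquad \int_0^t\frac{\dd s}{d(s)^2}\le\frac2{d(t)} .
\end{equation}

By a \emph{coefficient} we mean a smooth function of $(g,p)$. All linear combinations in this section have such coefficients. If $c$ is a coefficient, then $Dc$ is linear in $\p g$, and $\nabla c$ is linear in $(\p g,W)$. We have
\begin{equation}\label{DW}
DU=-\Phi,\qquad D\,\p_jU=-\p_j\Phi-\p_jV^k\,\p_kU,\qquad \Phi=(F,H_u),
\end{equation}
where $\Phi$ is linear in $\p g$. Let $e_i=\p_{x^i}+p_i\p_u$, and let $a^{ij}=\delta^{ij}+O(\delta)$ be the inverse of $g(e_i,e_j)$. The following identity is the only place in this section where the form of the Ricci tensor is used.

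\begin{lemma}\label{structure}
Each component of $\Phi$ satisfies
\begin{equation}\label{str}
a^{ij}\p_j\Phi=\p_jA^{ij}+D\beta^i+S^i .
\end{equation}
Here $A^{ij}=-A^{ji}$, the vector $\beta$ is linear in $\p g$, and $S$ is a linear combination of $\Ric$, $\p g\cdot\p g$ and $\p g\cdot W$.
\end{lemma}

\begin{proof}
The $e_i$ are orthogonal to $v$. There is a null vector $\bar v$, whose components are coefficients, such that
\[
g^{-1}=a^{ij}e_i\otimes e_j+v\otimes\bar v+\bar v\otimes v .
\]
For frame vectors $w_1,\dots,w_4$ write $[w_1w_2|w_3w_4]=w_1^\lambda w_2^\sigma w_3^\mu w_4^\nu\,\p_\lambda\p_\sigma g_{\mu\nu}$, and abbreviate $e_i$ to $i$. Let $\approx$ denote equality up to terms of the form $D\beta+S$.

On functions of $z$, the operator $D$ acts as $v$ and $\p_j$ acts as $e_j$. So, for every coefficient $c$,
\[
c\,[vw_2|w_3w_4]\approx0,\qquad c\,[jw_2|w_3w_4]\approx\p_j\big(c\,(\p_{w_2}g)(w_3,w_4)\big).
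\]
By \eqref{dH} it is enough to bring $c\,a^{ij}[jw|vv]$ to the form \eqref{str} for $w=v,e_k,\bar v$. The case $w=v$ is immediate. For the others, the components $(v,v)$ and $(v,e_j)$ of Eq.~\eqref{princ} give
\[
a^{jl}[jl|vv]\approx0,\qquad [j\bar v|vv]\approx a^{kl}\big([kl|jv]-[kj|lv]\big).
\]
With $\phi_j=(\p_{e_j}g)(v,v)$, it follows that
\begin{align*}
c\,a^{ij}[jk|vv]&\approx\p_l\big(c\,(\delta^l_ka^{ij}-\delta^i_ka^{lj})\,\phi_j\big),\\
c\,a^{ij}[j\bar v|vv]&\approx\p_k\big(c\,a^{ij}a^{kl}\{(\p_{e_l}g)(e_j,v)-(\p_{e_j}g)(e_l,v)\}\big).
\end{align*}
The differentiated expressions are antisymmetric in $(i,l)$ and in $(i,k)$ respectively.
\end{proof}

\begin{lemma}\label{continue}
Suppose that the smooth solutions of \eqref{HJ} on $\cD_T$ satisfy $|W|\le C\sqrt\delta/d+C_g$, uniformly in $T$. If $\delta$ is small, there is a smooth solution on $\cD_{1/2}$.
\end{lemma}

\begin{proof}
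The method of characteristics gives a solution for small $T$. It can be continued as long as $W$ stays bounded, for then the projected characteristic flow stays bi-Lipschitz. So only the region near $d=0$ needs attention.

By \eqref{DW}, $|DW|\le C|W|^2+C_g$. Take $d_0>0$ small, depending on $g$. A characteristic reaches $d=d_0$, or starts in $d\le d_0$, with $|W|\le2C\sqrt\delta/d_0$, and it leaves $\cD_T$ within a time $2d_0$. For small $\delta$ this is too short for that bound to double.
\end{proof}

\subsection{The logarithmic estimate}

\begin{proposition}\label{log}
Let $e^{-\Lambda}\le\delta$, and suppose that
\[
|g-\eta|\le\delta,\qquad |\p g|+|\Ric|\le\delta/\Lambda,\qquad |\p^2g|+|\p^3g|\le e^\Lambda .
\]
Then $f$ exists on $\cD_{1/2}$, and $|W|\le\sqrt\delta/d$.
\end{proposition}

\begin{proof}
We assume $|W|\le\sqrt\delta/d$ on $\cD_T$ and prove that $|W|\le C\delta/d$ there. Since $W=0$ initially, the proposition then follows by continuity and Lemma \ref{continue}. By \eqref{dist} and \eqref{DW} it suffices to show that along every characteristic $x(s)$
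\begin{equation}\label{goal}
\Big|\int_0^t\p_k\Phi(s,x(s))\,\dd s\Big|\le\frac{C\delta}{d(t)} .
\end{equation}

\emph{A rough bound.} The chain rule gives
\[
|\nabla^2V|+|\nabla^2\Phi|\le C(e^\Lambda d^{-2}+|\nabla W|),
\]
and in $\nabla^2\Phi$ the term $\nabla W$ carries a factor $\p g$. Differentiating \eqref{DW} we find
\[
|D\nabla W|\le C\sqrt\delta\,d^{-1}|\nabla W|+Ce^\Lambda d^{-3}.
\]
For small $\delta$ the Gronwall factor between the times $s$ and $t$ is at most $d(s)/d(t)$. Therefore
\begin{equation}\label{rough}
|\nabla W|+|\nabla^2\Phi|\le Ce^\Lambda d^{-2}.
\end{equation}

\emph{Decomposition into scales.} Let $\chi$ be a radial bump function on $\R^{n-1}$, of integral one and supported in $|y|\le1/2$. Then $y\chi=-\nabla\psi$ for a smooth radial $\psi$ supported in the same ball. Put $a_0(s)=a(s,x(s))$ and
\[
\chi_r(s,y)=r^{1-n}(\det a_0)^{-1/2}\chi(a_0^{-1/2}y/r),
\]
and define $\psi_r$ in the same way. Then $r\p_r\chi_r=r^2a_0^{ij}\p_i\p_j\psi_r$. For $r\le r_0=d(t)/2$ let
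\[
I(r)=\int_0^t\!\!\int\chi_r(s,y)\,\p_k\Phi(s,x(s)+y)\,\dd y\,\dd s .
\]
On the domain of integration $d\ge d(s)/2$. An integration by parts gives $|I(r_0)|\le C\delta/d(t)$. For $r_1=e^{-2\Lambda}r_0$, the bound \eqref{rough} shows that $I(r_1)$ differs from the integral in \eqref{goal} by at most $Cr_1e^\Lambda/d(t)\le C\delta$. As $\log(r_0/r_1)=2\Lambda$, it remains to prove that
\begin{equation}\label{scale}
|r\p_rI(r)|\le\frac{C\delta}{\Lambda\,d(t)} .
\end{equation}

\emph{One scale.} Let $K_i=r^2\p_i\p_k\psi_r$. Then
\[
\|K\|_{L^1}+r\|\nabla K\|_{L^1}+\|\p_sK\|_{L^1}\le C,
\]
where the last bound holds because $Da$ is linear in $\p g$. Two integrations by parts and Eq.~\eqref{str} give
\[
r\p_rI=\int_0^t\!\!\int K_i\,a_0^{ij}\p_j\Phi
=\int_0^t\!\!\int K_i\big(\p_jA^{ij}+D\beta^i+S^i+(a_0-a)^{ij}\p_j\Phi\big).
\]
The term with $A$ vanishes, since $\p_jK_i$ is symmetric. For the others we use
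\[
|\Phi|+|\beta|\le C\delta/\Lambda,\qquad |S|\le C\delta/(\Lambda d),\qquad |\nabla a|+|\nabla V|\le C/d .
\]
The spatial integral of $K_iS^i$ is $O(\delta/(\Lambda d(s)))$. So is that of the last term, after an integration by parts, because $|a-a_0|\le Cr/d(s)$. Finally, with $V_0=V(s,x(s))$,
\[
\int K_i\,D\beta^i\,\dd y=\frac{\dd}{\dd s}\int K_i\beta^i\,\dd y
-\int\big(\p_sK_i+\dv((V-V_0)K_i)\big)\beta^i\,\dd y .
\]
The first term on the right integrates in time to $O(\delta/\Lambda)$, and the second is $O(\delta/(\Lambda d(s)))$. This proves \eqref{scale}.
\end{proof}

\subsection{The H\"older estimate}

\begin{proposition}\label{holder}
Assume \eqref{NII}, let $b(t)=\|\p g(t)\|_{C^\alpha}$, and suppose that $b(0)\le3\delta$. Then $f$ exists on $\cD_{1/2}$, and $|W|\le C(\sqrt\delta/d+b)$.
\end{proposition}

\begin{proof}
For a vector field $J$ define
\[
\mathcal LJ=DJ+(\dv V)J-(J\cdot\nabla)V,\qquad\text{so that}\qquad \dv\mathcal LJ=(D+\dv V)\dv J .
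\]
For each component of $U$ put $B^i=a^{ij}\p_jU+\beta^i$. By Eqs.~\eqref{DW} and \eqref{str}, $\mathcal LB^i=-\p_jA^{ij}+E^i$, where $E$ is a linear combination of $\Ric$ and of terms quadratic in $(\p g,W)$. Let $J$ solve the transport equation $\mathcal LJ=E$, with $J=B=\beta$ at $t=0$. Since $\p_i\p_jA^{ij}=0$, the function $\dv(B-J)$ solves a homogeneous transport equation and hence vanishes. Thus
\begin{equation}\label{ell}
\p_i(a^{ij}\p_jU)=\dv(J-\beta).
\end{equation}

For $0<\rho<1-t$ let $\|\phi\|_{t,\rho}=\sup|\phi|+\rho^\alpha[\phi]_\alpha$, computed at time $t$ on the ball $\{d\ge\rho\}$. This is an algebra norm. Assume that on $\cD_T$, for all $t$ and $\rho$,
\begin{equation}\label{boot}
\|U\|_{t,\rho}+\rho\|J\|_{t,\rho}\le\sqrt\delta .
\end{equation}
At $t=0$ the left-hand side is $O(\delta)$. Under this assumption all coefficients have bounded norms.

The interior Schauder estimate \cite[Theorem 8.32]{GT} bounds the $C^{1,\alpha}$ norm of a solution of $\p_i(a^{ij}\p_jU)=\dv h$ by $C(\|U\|_\infty+\|h\|_{C^\alpha})$, where $C$ depends on the ellipticity and on $\|a\|_{C^\alpha}$. We apply it to \eqref{ell}, rescaled to balls of radius $\rho/2$, and obtain
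\begin{equation}\label{sch}
\|W\|_{t,\rho}+\|\nabla V\|_{t,\rho}\le C\big(\sqrt\delta/\rho+b(t)\big).
\end{equation}

Put $\rho_s=\rho+(t-s)/2$. By \eqref{dist}, the backward characteristic flow maps $\{d\ge\rho\}$ at time $t$ into the convex set $\{d\ge\rho_s\}$ at time $s$. By \eqref{sch} its Lipschitz constant is at most $C(\rho_s/\rho)^{C\sqrt\delta}\le C\rho_s/\rho$. So composition with this flow is bounded from $\|\cdot\|_{s,\rho_s}$ to $\|\cdot\|_{t,\rho}$. Integrating the transport equations for $U$ and $J$ we get
\begin{align*}
\|U\|_{t,\rho}&\le C\int_0^tb\,\dd s\le C\delta,\\
\|J\|_{t,\rho}&\le Cb(0)+C\int_0^t\Big(\|\Ric(s)\|_{C^\alpha}+b(s)^2+\frac\delta{\rho_s^2}\Big)\dd s\le\frac{C\delta}\rho .
\end{align*}
This improves \eqref{boot}. By continuity \eqref{boot} and \eqref{sch} hold as long as the solution exists, and Lemma \ref{continue} concludes the proof.
\end{proof}

\subsection{The linearized flow}

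A bound on $W$ controls all the variations of the central geodesic, including those which leave the hypersurface. Let $(\mathsf x,\mathsf u,\mathsf p)$ solve the linearization of \eqref{char}, and put
\[
\omega=\mathsf u-p\cdot\mathsf x,\qquad w=\mathsf p-Q\mathsf x-Z\omega .
\]
The variation of a function $\phi(z,p)$ is $\nabla\phi\cdot\mathsf x+\phi_u\omega+\phi_p\cdot(w+Z\omega)$. From \eqref{DW} and the chain rule,
\begin{gather*}
DQ=-\nabla F-Q\nabla V,\qquad DZ=-\nabla H_u-(\nabla V)^TZ,\\
F_u+QH_{pu}=\nabla H_u,\qquad F_p+QH_{pp}=(\nabla V)^T+H_u .
\end{gather*}
When these are substituted the second derivatives of $g$ cancel, and we are left with
\begin{equation}\label{lin}
\begin{gathered}
\omega'=-H_u\omega,\qquad w'=-\big((\nabla V)^T+H_u\big)w,\\
\mathsf x'=(\nabla V)\mathsf x+H_{pp}w+(H_{pu}+H_{pp}Z)\omega .
\end{gathered}
\end{equation}

\begin{proposition}\label{flow}
Let $g$ be a normalized rough metric. Let $\Psi^\eps$ be the flow of $g_\eps$, and $X^\eps$ its position component.
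\begin{itemize}
\item[(i)] In class I there is $t_*>0$, independent of $g$, such that $|\dd\Psi^\eps_{t,s}|\le C\eps^{-\theta/2}$ for $|t-s|\le t_*$ and small $\eps$.
\item[(ii)] In class II, for $|s|,|t|\le1/8$, we have $|\dd X^\eps_{t,s}|\le C(1+\|\p g_\eps(s)\|_{C^\alpha})$. Moreover, for a fixed initial point,
\begin{equation}\label{cone}
\big|X^\eps_{t,s}(\varpi_1)-X^\eps_{t,s}(\varpi_2)-(t-s)(\varpi_1-\varpi_2)\big|\le\tfrac12|t-s|\,|\varpi_1-\varpi_2| .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\Lambda=2\log(1/\eps)$. Since $|\p^jg_\eps|\le C\delta\eps^{1-j}$ for $j=2,3$, the metric $g_\eps(z_0+z/\Lambda)$ satisfies the hypotheses of Proposition \ref{log} for every $z_0$. On the central characteristic $d\ge1/4$, so $W$ and the coefficients of \eqref{lin} are bounded. In the original coordinates this means that, in a time $1/(2\Lambda)$, the norm $\Lambda|\dd X|+|\dd\varpi|$ grows at most by a fixed factor $C_0>1$. Iterating,
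\[
|\dd\Psi^\eps_{t,s}|\le C\Lambda\,C_0^{2\Lambda|t-s|}=C\Lambda\,\eps^{-4|t-s|\log C_0}.
\]
It suffices to take $t_*\le\theta/(16\log C_0)$.

(ii) Let $b=\|\p g_\eps(\cdot)\|_{C^\alpha}$. By \eqref{NII} there is $t_1\in[-1/4,-1/8]$ with $b(t_1)\le3\delta$. Extend the given geodesic to the time $t_1$ and apply Proposition \ref{holder} from there. Along the geodesic $|W|\le C(\sqrt\delta+b)$. Thus $H_{pp}=\mathrm{Id}+O(\delta)$, and the other coefficients of \eqref{lin} have $L^1$ norm $O(\sqrt\delta)$. The first bound follows, the factor $1+b(s)$ coming from the definition of $w(s)$.

If the initial point is fixed, then $\mathsf x(s)=0$, $\omega\equiv0$ and $w(s)=\mathsf p(s)$. Hence
\[
(\mathsf x,\mathsf u)(t)=(t-s)\big((\mathsf p(s),0)+O(\sqrt\delta)|\mathsf p(s)|\big).
\]
Since $p=O(\delta)$, the differential of $\varpi\mapsto X^\eps_{t,s}(\varpi)-(t-s)\varpi$ has norm at most $C\sqrt\delta\,|t-s|$. Integration along a great circle gives \eqref{cone}.
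\end{proof}

\section{Proofs III: Geodesics and convexity}

\subsection{Uniqueness and stability (Theorem \ref{main}(a),(b))}

Existence follows from Lemma \ref{limit}, and uniqueness is the case $\fd=0$ of (b). A compact geodesic is covered by finitely many normalized charts, and H\"older estimates can be composed. So it suffices to prove (b) over a time $t_*$, when $g$ is normalized and $\tilde g$ satisfies \eqref{NI}. We may assume that the two geodesics start at the same time $t_0$, with speeds comparable to one. The mass $m=\sqrt{-g(v,v)}$ is a H\"older function of $(g,v)$, so by passing to the lifts we may also assume that both are null.

Let $\sigma=(t,X)$ be the null geodesic of $\tilde g$, and let $\zeta$ be the spatial part of $\tilde g(\dot\sigma,\cdot)$. We have
\begin{equation}\label{mom}
\frac{\dd}{\dd s}\,\tilde g_\eps(\dot\sigma,\p_\lambda)=\tfrac12(\p_\lambda\tilde g_\eps)(\dot\sigma,\dot\sigma)
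+\tilde g_\eps\big(\ddot\sigma+\tilde\Gamma_\eps(\dot\sigma,\dot\sigma),\p_\lambda\big).
\end{equation}
By \eqref{rate} and an integration by parts, the integrals of the last term are $O(\eps^\theta)$. In the preceding term we replace $\p\tilde g_\eps$ by $\p g_\eps$, at a cost $O(\fd/\eps)$. We also replace $\dot\sigma$ by the $g_\eps$-null vector determined by $\zeta$, at a cost $O(\eps+\fd)$. Let $\cH^\eps$ be the Hamiltonian of $g_\eps$, and let $\mathfrak e=\eps^\theta+\fd/\eps$, which will be small. By \eqref{dH},
\[
X'=\cH^\eps_\zeta(t,X,\zeta)+O(\mathfrak e),\qquad \zeta=\zeta^*+O(\mathfrak e),\qquad
\zeta^*(t):=\zeta(t_0)-\int_{t_0}^t\cH^\eps_X(t',X,\zeta)\,\dd t' .
\]
The functions $\cH^\eps_\zeta$ and $\cH^\eps_X$ are Lipschitz in $\zeta$, uniformly in $\eps$. Therefore $(X,\zeta^*)$ solves the system \eqref{ham} of $g_\eps$ with a \emph{pointwise} error $O(\mathfrak e)$. So does $Y^*=(X,\zeta^*/|\zeta^*|)$ for the induced system.

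Let $\tilde Y=(X,\zeta/|\zeta|)$. Differentiating $s\mapsto\Psi^\eps_{t,s}(Y^*(s))$ and using Proposition \ref{flow}(i), we obtain
\[
|\tilde Y(t)-\Psi^\eps_{t,t_0}(\tilde Y(t_0))|\le C\eps^{-\theta/2}\,\mathfrak e .
\]
The same estimate holds for the corresponding curve $Y$ of the geodesic of $g$. Hence
\[
|Y(t)-\tilde Y(t)|\le C\eps^{-\theta/2}(\eps^\theta+\fd/\eps).
\]
We take $\eps=\fd^{1/2}$, or let $\eps\to0$ if $\fd=0$. This shows that the two geodesics, parametrized by $t$, are $O(\fd^{\theta/4})$-close in $C^1$.

In this parametrization they are uniformly $C^{1,1}$, and the affine parameter is recovered from $(\log\dot t\,)'=-\Gamma^0[\gamma]$. By \eqref{cont} the functions $\dot t$ also differ by at most a power of $\fd$. This proves the estimate in the affine parametrization. \qed

\subsection{Boundaries of causal futures (Theorem \ref{main}(c))}

Let $g$ be normalized, of either class, and consider its lift. Let $R_t(o)\subset\R^n$ be the slice at time $t>t(o)$ of the causal future of $o$ in the chart.

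\begin{lemma}\label{bdry}
The set $R_t(o)$ is compact. Every causal curve from $o$ to a point of $\p R_t(o)$ is a null geodesic up to parametrization.
\end{lemma}

\begin{proof}
The causal vectors $(1,X')$ form an ellipsoid. So the causal curves, parametrized by $t$, are the solutions of
\[
X'=E_0(\hat g)+E_1(\hat g)\,c(t),\qquad |c|\le1,
\]
where $E_0,E_1$ are smooth and the control $c$ is measurable. Compactness follows from the weak-$*$ compactness of the set of controls.

In both classes the metric is Lipschitz in $X$, with a constant integrable in $t$. By Gronwall's inequality each control generates a flow of homeomorphisms, and the corresponding flows of $\hat g_\eps$ converge to it uniformly in $c$. In particular the slices $R_t^\eps(o)$ converge to $R_t(o)$ in the Hausdorff distance.

It follows that every $q\in\p R_t(o)$ is a limit of points of $\p R_t^\eps(o)$, for a small ball about $q$ eventually meets both $R^\eps_t(o)$ and its complement. These points are reached from $o$ by null geodesics of the smooth metrics $\hat g_\eps$. By Lemma \ref{limit}, $q$ is reached by a null geodesic of $\hat g$.

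Now let $\sigma$ be any causal curve from $o$ to $q$. Since the flow of its control is an open map,
\begin{equation}\label{sub}
\sigma(t_2)\in\p R_{t_2}(\sigma(t_1))\qquad\text{for }t_1<t_2\le t .
\end{equation}
Given a partition, we can therefore replace each piece of $\sigma$ by a null geodesic. The broken geodesic so obtained joins $o$ to $q$, so it also satisfies \eqref{sub}. It has no corners, because a short symmetric chord across a corner would be timelike, against \eqref{sub}. After rescaling the affine parameters it is thus a single null geodesic. As the mesh tends to zero these geodesics converge uniformly to $\sigma$, and Lemma \ref{limit} applies.
\end{proof}

Let $\sigma$ be a short maximizing causal curve in $M$, from $o$ to $q$, of length $\ell$. Lift it by setting $y$ equal to the proper time. The lifted curve is causal and ends at $(q,\ell)$, while $(q,y)$ is not in the causal future of $(o,0)$ for $y>\ell$. By Lemma \ref{bdry} it is a null geodesic, so $\sigma$ is a geodesic. This completes the proof of Theorem \ref{main}. The argument applies equally in class II.

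\subsection{Convex neighborhoods (Theorem \ref{convex})}\label{cvx}

Let $g$ be normalized of class II.

\emph{Uniqueness.} Letting $\eps\to0$ in Eq.~\eqref{mom}, we see that a null geodesic of $\hat g$ solves \eqref{ham} almost everywhere. Since $\p g_\eps\to\p g$ in $L^2_tC^0_X$, it solves the system of $\hat g_\eps$ with an error $\mathfrak e_\eps(t)$ which tends to zero in $L^2$. By Proposition \ref{flow}(ii),
\[
|X(t)-X^\eps_{t,t_0}(Y(t_0))|\le C\Big|\int_{t_0}^t\big(1+\|\p g_\eps(s)\|_{C^\alpha}\big)|\mathfrak e_\eps(s)|\,\dd s\Big|\longrightarrow0 .
\]
So the curve is determined by its initial data, and the linear equation for $\dot t$ then determines its affine parameter. By Lemma \ref{limit}, geodesics depend continuously on the initial vector.

\emph{The neighborhoods.} Let $\cC=\{|t|+|X|/2<r\}\subset M$, with $r\le1/8$. The functions $t\pm|X|/2$ increase along future causal curves. Hence $\cC$ is causally convex in the chart and its causal diamonds are compact, so it is globally hyperbolic.

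Fix $o\in\cC$, write $R_t=R_t((o,0))$, and let $X_t(\varpi)$ be the position at time $t$ of the null geodesic of $\hat g$ from $(o,0)$ with initial direction $\varpi$. The estimate \eqref{cone} passes to the limit, so $X_t$ embeds $S^{n-1}$ onto a topological sphere $S_t\subset R_t$. By Lemma \ref{bdry}, $\p R_t\subset S_t$. The unbounded component of $\R^n\setminus S_t$ is therefore disjoint from $R_t$. By the Jordan--Brouwer theorem its boundary is $S_t$, and we conclude that
\begin{equation}\label{sphere}
\p R_t=S_t .
\end{equation}

\emph{Connecting geodesics.} Let $q\in J^+_\cC(o)$, $q\ne o$. Let $\tau(q)$ be the largest $y$ such that $(q,y)$ is in the causal future of $(o,0)$. This is the maximal length of a causal curve from $o$ to $q$, and by the previous subsection every curve which attains it is a geodesic.

Conversely, let $\gamma$ be any causal geodesic from $o$ to $q$, and let $\ell$ be its length. By \eqref{sphere}, $(q,\ell)\in\p R_t$. If $\ell<\tau(q)$, we could lift a maximizer with $y$ equal to $\ell/\tau(q)$ times its proper time. This curve would reach $(q,\ell)$ without being null, against Lemma \ref{bdry}. Thus $\ell=\tau(q)$, and the injectivity of $X_t$ shows that $\gamma$ is unique.

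This proves (b) and the bijectivity of $\exp_o$. Moreover, $\gamma$ is timelike exactly when $\tau(q)>0$, that is, when $q\in I_\cC^+(o)$. The map $\exp_o$ is continuous. So is its inverse, by Lemma \ref{limit} and the uniqueness just proved, since $|\exp_o^{-1}q|$ is comparable to $t(q)-t(o)$.

\emph{Gauss' Lemma.} The preceding conclusions hold for $g_\eps$ too. For $t>t(o)$ the null cone of $(o,0)$ in $\hat g_\eps$ is a smooth embedded hypersurface, orthogonal to its generators $(\dot\gamma_\eps,m_\eps)$. Where $m_\eps>0$ it is the graph of $\tau_\eps$. Hence $\tau_\eps$ is smooth there, and
\[
m_\eps\,\dd\tau_\eps=-g_\eps(\dot\gamma_\eps,\cdot).
\]
If $q_\eps\to q\in I^+_\cC(o)$, then $q_\eps$ is eventually in the chronological future of $o$ for $g_\eps$. By Lemma \ref{limit} and uniqueness, the connecting geodesics converge in $C^1$ to the one from $o$ to $q$. Thus $\tau_\eps$ and $\dd\tau_\eps$ converge locally uniformly. In the parametrization on $[0,1]$ we have $m=\tau$, and $D_o^2=-\tau^2$. This proves (c).

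\emph{The Lipschitz bounds.} A timelike vector $v$ has smooth coordinates $(y,\varpi)$, where $y=\sqrt{-g(v,v)}$ and $\varpi$ is the direction associated with the null vector $(v,y)$. In these coordinates $\exp_o$ is the composition
\[
(y,\varpi)\mapsto(t,\varpi)\mapsto(t,X_t(\varpi))=(q,\tau(q))\mapsto q .
\]
The second map is locally bi-Lipschitz by \eqref{cone}. So is the first, because the $y$-component of $X_t(\varpi)$ is Lipschitz and its $t$-derivative is locally bounded below by a positive constant. The third is locally bi-Lipschitz because $\tau$ is $C^1$. \qed

\begin{remark}
For a smooth metric the argument only needs \eqref{cone}, which also follows from Proposition \ref{log}. Thus, if $g$ is smooth and satisfies \eqref{NI} and $|\p^2g|+|\p^3g|\le K$, with $K\ge1/\delta$, then Theorem \ref{convex} holds on neighborhoods of size comparable to $1/\log K$. A curvature bound $K$ alone gives the scale $K^{-1/2}$.
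\end{remark}

\subsection{The counterexamples (Theorem \ref{sharp})}

\emph{A family of pp-waves.} Let $\chi\in C_c^\infty(\R^2)$ be non-zero, even in each variable, and supported in $\{1<|x|<2,\ 0<|x_2|<|x_1|\}$. The function
\[
\varphi_0(x)=-\frac1{2\pi}\int\log\frac{|x-y|}{|y|}\,\chi(y)^2\,\dd y
\]
is smooth, has bounded gradient, and is $O(\log(2+|x|))$. For $|x|\le1$ it equals $c(x_1^2-x_2^2)+O(|x|^4)$. Here $c>0$, because $y_1^2>y_2^2$ on the support of $\chi$. Let $M_k=k$ or $M_k=k^{-1/2}$, and put
\begin{gather*}
\mu=\sum_{k\ge1}M_k\,\chi(2^kx),\qquad \varphi=\sum_{k\ge1}M_k^2\,4^{-k}\varphi_0(2^kx),\\
g_0=-2\,\dd u\,\dd v+\varphi\,\dd u^2+\dd x_1^2+\dd x_2^2 .
\end{gather*}
Then $\Delta\varphi=-\mu^2$ and $\Ric(g_0)=\frac12\mu^2\dd u^2$. This tensor is in every $L^p_{loc}$, $p<\infty$, and it is continuous if $M_k=k^{-1/2}$. The metric $g_0$ is $C^{1,\alpha}$ for all $\alpha<1$, and it is smooth for $x\ne0$. Splitting the series at $k=j$, we find for $2^{-j-1}<|x|\le2^{-j}$
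\begin{equation}\label{asym}
\varphi(x)=c\,(x_1^2-x_2^2)\sum_{k\le j}M_k^2+O(M_j^2|x|^2).
\end{equation}

\emph{Trading matter for waves.} We now replace each beam of null dust by a high-frequency gravitational wave, following the idea of Choquet-Bruhat \cite{CB}. Over the annulus $2^{-k}<|x|<2^{1-k}$ put $\vartheta=\lambda u$ and
\begin{gather*}
P=\mu\begin{pmatrix}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\cos\vartheta\end{pmatrix},\qquad B_i=-\p_j\p_\vartheta P_{ij},\\
g=g_0+\lambda^{-1}P_{ij}\,\dd x^i\dd x^j+2\lambda^{-2}B_i\,\dd x^i\dd v .
\end{gather*}
Omit for the moment the last term, and let $h=\mathrm{Id}+P/\lambda$ be the transverse metric. The Ricci tensor is then given by $\Ric_{v\nu}=0$, $\Ric_{ij}=\Ric(h)_{ij}=O(1/\lambda)$, and
\begin{align*}
\Ric_{ui}&=\tfrac12\big(\dv_h\p_uh-\dd\operatorname{tr}_h\p_uh\big)_i=\tfrac12\p_j\p_\vartheta P_{ij}+O(1/\lambda),\\
\Ric_{uu}&=-\tfrac12\Delta_h\varphi-\tfrac12\operatorname{tr}_h\p_u^2h+\tfrac14|\p_uh|_h^2
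=\tfrac12\mu^2-\mu^2+\tfrac12\mu^2+O(1/\lambda).
\end{align*}
By Eq.~\eqref{princ}, up to $O(1/\lambda)$ the omitted term only adds $-\frac12\p_\vartheta^2B_i=\frac12B_i$ to $\Ric_{ui}$. This cancels the remaining term of order one.

Thus, over the annulus, $\Ric(g)$ is $1/\lambda$ times a smooth function of $(x,\vartheta,1/\lambda)$, periodic in $\vartheta$ and supported over $\operatorname{supp}\mu$. Choose $\lambda=\lambda_k$ so large that there
\[
\|\Ric(g)\|_{C^{1-1/(k+1)}}\le2^{-k},\qquad |g-g_0|\le8^{-k},\qquad |\p(g-g_0)|\le CM_k .
\]
Near $x=0$ the resulting metric $g$ is Lorentzian and lies in every $W^{1,p}_{loc}$, $p<\infty$. It is $C^1$ if $M_k=k^{-1/2}$. Its Ricci tensor has no singular part on $\{x=0\}$: a cutoff at $|x|\sim r$ in Eq.~\eqref{ric} produces an error bounded by $r^{-1}\int_{|x|\le r}|\p g|$, which tends to zero. So $\Ric(g)$ is H\"older continuous. Moreover $g=g_0$ near each point with $x_1x_2=0$ and $x\ne0$.

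\emph{Proof of (a).} Let $M_k=k$. By \eqref{asym}, $\varphi(x_1,0)\ge c'x_1^2\log^3(1/|x_1|)$ for small $x_1\neq 0$, with $c'>0$. So $\varphi(\cdot,0)^{-1/2}$ is integrable at $0$, and there is a solution of $\dot\xi=\varphi(\xi,0)^{1/2}$ with $\xi(0)=0$ and $\xi(s)>0$ for $s>0$. It satisfies $\ddot\xi=\frac12\p_1\varphi(\xi,0)$. The two curves
\[
u=s,\qquad x=(\pm\xi(s),0),\qquad \dot v=\varphi(\xi,0)+m^2/2,\qquad v(0)=0,
\]
are geodesics of $g_0$, and for $s>0$ also of $g$. They have the same initial vector, which is timelike for $m>0$ and null for $m=0$.

\emph{Proof of (b).} Let $M_k=k^{-1/2}$. Both $\p g_0$ and $\p g$ vanish at $x=0$, so the line $x=0$, $u=v$ is a timelike geodesic of both metrics. Consider the segment $0\le u\le\ell$, of length $\sqrt2\,\ell$; any other segment is treated in the same way. By \eqref{asym}, $\varphi(0,x_2)/x_2^2\to-\infty$ as $x_2\to0$. So for $x=(0,r\sin(\pi u/\ell))$ and small $r>0$ we have
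\[
\mathcal I=\int_0^\ell\big(|\dd x/\dd u|^2+\varphi(x)\big)\,\dd u<0 .
\]
Choose $v(u)$, with the same endpoints as before, so that the speed is constant. The resulting curve is timelike, and for both metrics its squared length is $2\ell^2-\ell\,\mathcal I>2\ell^2$.

\emph{Proof of (c).} The polarized Gowdy metric
\[
e^{2\sigma}(-\dd t^2+\dd z^2)+t\,(e^{2\psi}\dd x^2+e^{-2\psi}\dd y^2)
\]
is Ricci flat when
\[
\psi_{zz}=\psi_{tt}+\psi_t/t,\qquad \sigma_t=t(\psi_t^2+\psi_z^2)-1/(4t),\qquad \sigma_z=2t\psi_t\psi_z .
\]
Near $(t,z)=(1,0)$ we solve the wave equation in the direction $z$, with data
\[
e^{-2\psi(t,0)}/t=1+|t-1|^{1+\alpha},\qquad \psi_z(t,0)=0 .
\]
Integration along the characteristics shows that $\psi$ is $C^{1,\alpha}$, even in $z$, and a $C^1$ limit of smooth solutions. The same then holds for $\sigma$. Thus the metric is $C^{1,\alpha}$, and it is Ricci flat by Eq.~\eqref{ric}.

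For the unit spacelike geodesics in $y=z=0$ with momentum $te^{2\psi}\dot x=1$, the equations reduce to a one-dimensional motion with first integral
\[
e^{2\sigma}\dot t^{\,2}=|t-1|^{1+\alpha}.
\]
The potential has a critical point at $t=1$, so $t\equiv1$ is a solution. Since $|t-1|^{-(1+\alpha)/2}$ is integrable, a second solution leaves $t=1$ with zero initial speed. \qed

\end{document}
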